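\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\W}{\mathcal W}
\newcommand{\Cw}{\mathsf C}
\newcommand{\Dw}{\mathsf D}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\tZ}{\widetilde Z}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Stacks of disks and the classification of touching waves\\ in constant vorticity flows}
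\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hur and Wheeler proved that a deep flow of constant vorticity carries a periodic touching wave when the dimensionless gravity $\eps$ is small. We show that it carries at least a constant multiple of $1/\eps$ of them, and we determine all touching Stokes waves whose height is at most a small multiple of $1/\eps$. For each $n$ in this range, exactly one consists of $n$ nearly circular disks of fluid stacked on the limiting Crapper wave and, if $n\ge1$, exactly one consists of $n$ disks stacked on nearly flat water. There are no others. These are the shapes which Dyachenko and Hur predicted numerically. The proof rests on a semilinear equation for the square root of the derivative of the conformal map.
\end{abstract}

\section{Introduction}

This paper concerns steady periodic gravity waves on a two dimensional, infinitely deep flow of constant vorticity, without surface tension. Computations \cite{SS,TP} showed long ago that such a wave can overhang, and can even touch its neighbor and trap a bubble of air. Dyachenko and Hur \cite{DH} found that the number of touching waves grows with the vorticity. They conjectured that in the limit of infinite vorticity these waves become vertical stacks of any number of circular disks, resting either on flat water or on the limiting Crapper wave \cite{Crapper}. Solitary waves with several disks had been computed by Vanden-Broeck \cite{VB}.

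Hur and Wheeler \cite{HW} gave the first existence proof for overhanging and touching waves, by perturbing their exact solution for zero gravity \cite{HW0}, whose profile is Crapper's. Gon\c calves \cite{Gon} joined such waves to a laminar flow. Cadiot and Haziot \cite{CH} proved with computer assistance that, for one choice of gravity, vorticity and finite depth, the bifurcation curve of Constantin, Strauss and V\u arv\u aruc\u a \cite{CSV} reaches a touching wave. These results concern the first touching wave, which carries no disk. The work closest to ours is that of D\'avila, del Pino, Musso and Wheeler \cite{DPMW}, who constructed a solitary wave by gluing one disk to a strip through a small copy of the `hairpin' domain of \cite{HHP}. They proposed gluing a disk to a Crapper wave as a further problem, and singled out vertical stacks as a harder one.

Here we construct all the touching waves predicted in \cite{DH}. The number of disks need not stay fixed as gravity tends to zero, and may be as large as a constant times its reciprocal. We also prove the converse: among symmetric waves with one crest per period, and in the corresponding range of heights, each of these shapes occurs exactly once and no other touching wave exists.

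Thin necks are a singular feature of the fluid domain, but not of the equation that we use. Our unknown is the square root of the derivative of the conformal map. In a strip, a stack of disks is then a sum of distant translates of $\sech(\sigma/2)$, and a hairpin is simply the overlap of two neighboring tails. The distances between the translates are fixed by a balance law, which says that each neck bears the weight of the disks above it. Square roots of conformal derivatives and quadratic differentials have been used for related problems without gravity; see, for instance, \cite{ABKT,KTC}. Balance laws are familiar from the gluing of constant mean curvature surfaces \cite{Kap}, an analogy stressed in \cite{DPMW}. We also borrow the complex ODE argument of \cite{HW} and a uniqueness argument of Okamoto \cite{Oka}.

Section~\ref{sec:prelim} states the results and Section~\ref{sec:reform} reformulates the problem. The waves are constructed in Section~\ref{sec:exist} and classified in Section~\ref{sec:class}. Section~\ref{sec:ext} records what is left open.

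\section{Preliminaries and the statement of the results}\label{sec:prelim}

\subsection{Stream function formulation}

Let $g$ denote gravity, $\omega$ the vorticity and $k$ the wave number. We measure lengths in units of $1/k$ and velocities in units of $|\omega|/2k$, and put
\[
\eps=4gk/\omega^2>0 .
\]
This is $4G/\varOmega^2$ in the notation of \cite{HW}. We seek a fluid region $D$, $2\pi$ periodic in $x$ and lying below a smooth surface $S$ with outer normal $\nu$, and a periodic stream function $\Psi$ with
\begin{equation}\label{stream}
\begin{aligned}
&\nabla^2\Psi=2&&\text{in }D,\\
&\Psi=0,\qquad \partial_\nu\Psi=q:=\sqrt{R^2-2\eps y}>0\qquad&&\text{on }S,\\
&\nabla\Psi-(0,2y+c)\to(0,0)&&\text{as }y\to-\infty
\end{aligned}
\end{equation}
for some $c\in\R$. The velocity is $(\Psi_y,-\Psi_x)$. The sign of $\partial_\nu\Psi$ means that the vorticity is adverse, as it is in \cite{HW,DH}. The troughs lie at $y=0$, so that $R$ is the fluid speed at a trough.

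A \emph{Stokes wave} is a solution which is even in $x$, has a crest on $x=0$ and troughs on $x=\pm\pi$, and along whose surface $y$ has nonzero derivative between crest and trough. Its \emph{height} $H$ is the value of $y$ at the crest. Let $\xi=-x$ on the open half of the profile between the crest and the trough at $x=-\pi$. The wave is \emph{admissible} if $0<\xi\le\pi$. An admissible wave is \emph{embedded} if $\xi<\pi$ throughout, and \emph{touching} otherwise. We also allow \emph{overlapping} waves, for which $\xi>\pi$ somewhere. These are not physical, and are understood through the locally injective conformal map of Section~\ref{sec:disk}.

\subsection{Exact solutions for zero gravity}

Let $\eps=0$. Flat water solves \eqref{stream} for every $R$. For every $R>2$ there is also the solution of \cite{HW0}, which we call the \emph{Crapper wave}. It is given, for $0<t<\pi$, by
\begin{equation}\label{crapper}
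y+i\xi=it+\frac{4Ae^{it}}{1-Ae^{it}}+\frac{4A}{1+A},\qquad R=2\,\frac{1+A^2}{1-A^2},\qquad 0<A<1,
\end{equation}
and has height $2\sqrt{R^2-4}$. For each $t$ we have $\partial\xi/\partial A>0$. The Crapper wave touches when $A=0.45467\ldots$ (see \cite{Crapper,HW}), that is, when
\[
R=R_*=3.042\ldots\in(3,\pi).
\]
Finally, a disk of radius $R$ in rigid rotation, with $\Psi=\frac12(x^2+y^2-R^2)$, satisfies the first two lines of \eqref{stream}.

\subsection{Statement of the results}

Fix a compact interval $I$ with $[3,4]\subset I\subset(2,\infty)$. In Theorems~\ref{thm:over} and \ref{thm:touch}, $o(1)$ denotes a quantity which tends to zero with $(n+1)\eps$, uniformly in all other parameters.

\begin{theorem}[Overhanging waves]\label{thm:over}
There is $\delta>0$ such that, whenever $(n+1)\eps\le\delta$, there are continuous curves of Stokes waves $\Cw_n(R)$, for $n\ge0$, and $\Dw_n(R)$, for $n\ge1$, parametrized by the trough speed $R\in I$, with the following shape.

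One period of the surface consists of a base and $n$ further pieces, stacked above the crest of the base. The base is within $o(1)$ of the Crapper wave \eqref{crapper} for $\Cw_n(R)$, and of flat water for $\Dw_n(R)$. Each further piece is within $o(1)$ of a circle of radius $R$. The neck below the $j$th circle, counted upward, has width
\[
(\pi+2)(n-j+1)\,\eps\,(1+o(1)).
\]
The height is $(2\sqrt{R^2-4}+2nR)(1+o(1))$ for $\Cw_n(R)$, and $2nR(1+o(1))$ for $\Dw_n(R)$.
\end{theorem}

\begin{theorem}[Touching waves]\label{thm:touch}
On each of these curves there is $R^\sharp\in I$ such that the wave is embedded for $R<R^\sharp$, touching for $R=R^\sharp$ and overlapping for $R>R^\sharp$. Moreover, $R^\sharp=R_*+o(1)$ on $\Cw_n$, and $R^\sharp=\pi+o(1)$ on $\Dw_n$.
\end{theorem}

We write $\Cw_n^\sharp$ and $\Dw_n^\sharp$ for these touching waves.

\begin{theorem}[Classification]\label{thm:class}
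There is $\delta'>0$ such that every touching Stokes wave with $\eps(1+H)\le\delta'$ is one of the waves $\Cw_n^\sharp$, $\Dw_n^\sharp$. Likewise, every admissible Stokes wave with $\eps(1+H)\le\delta'$ and $R\in I$ is one of the waves $\Cw_n(R)$, $\Dw_n(R)$.
\end{theorem}

The formulas for the heights now give a count.

\begin{corollary}
For $\eps\le\delta$ there are at least $2\lfloor\delta/\eps\rfloor-1$ touching Stokes waves. The number of touching Stokes waves of height at most $H$ is asymptotic to
\[
\Big(\frac1{2R_*}+\frac1{2\pi}\Big)H\qquad\text{as $H\to\infty$ and $\eps H\to0$.}
\]
\end{corollary}

The waves of \cite{HW} are those with $n=0$. The shapes found in \cite{DH} at the beginning and at the end of the $n$th `gap' of unphysical solutions are those of $\Cw_{n-1}^\sharp$ and $\Dw_n^\sharp$, respectively. Note that Theorem~\ref{thm:class} does not assume closeness to any given profile.

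\section{Reformulation}\label{sec:reform}

\subsection{Reformulation in the unit disk}\label{sec:disk}

We parametrize one period of $D$ conformally by $x+iy=iZ(\zeta)$, $\zeta\in\D$, where $Z=\log\zeta+\tZ$. Here $\tZ$ is holomorphic with real Taylor coefficients, and $\tZ(-1)=0$. The crest corresponds to $\zeta=1$. Our unknown is the function $\ph$ defined by
\[
\zeta Z_\zeta=\ph^2,\qquad \ph(0)=1 .
\]
It is holomorphic, smooth and free of zeros on $\overline\D$. For $\zeta=e^{it}$ with $0<t<\pi$ we have $Z=y+i\xi$ and $Z_t=i\ph^2$. Let $\theta=2\Im\log\ph$. The monotonicity of a Stokes wave means that $0<\theta<\pi$ for $0<t<\pi$, and then $\ph$ maps the upper half disk into the first quadrant.

The first and last lines of \eqref{stream} say that $\Psi_y+i\Psi_x=F+2y$, where $F$ is holomorphic in $\D$ and $F(0)=c$. The boundary conditions say that the velocity is tangent to $S$ and has size $q$, that is,
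\begin{equation}\label{V}
V:=F+2y=q\,\overline\ph/\ph=qe^{-i\theta}\qquad\text{on }\partial\D .
\end{equation}
Let $\Pi$ be the projection onto nonnegative Fourier modes. Multiplying \eqref{V} by $\ph$ and conjugating, we see that \eqref{V} holds for some such $F$ if and only if
\begin{equation}\label{main}
\Pi(q\ph-2y\overline\ph)=c .
\end{equation}
A bounded holomorphic solution of \eqref{main} with $q>0$ is smooth. Indeed, $y$ and $q$ have one more derivative than $\ph$, and we can iterate the H\"older estimates for commutators in
$q\ph=c+2y+2[\Pi,y]\overline\ph-[\Pi,q]\ph$.

Let $K=(\zeta F_\zeta+\ph^2)\ph^2$. This function is holomorphic and $K(0)=1$. Differentiating \eqref{V} gives
\begin{equation}\label{K}
K=|\ph|^4-q\theta_t|\ph|^2-iq_t|\ph|^2\qquad\text{on }\partial\D .
\end{equation}

\subsection{Reformulation in a strip}

On $\Sigma=\{\sigma=s+i\tau:|\tau|<\pi/2\}$ put
\[
\zeta=\tanh(\sigma/2),\qquad b=2^{-1/2}\sech(\sigma/2),\qquad b_1=\zeta b=-2b',\qquad f=b\ph .
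\]
Primes denote derivatives in $\sigma$ or $s$. Since $b^2=\zeta'$, multiplication by $b$ is a unitary map from $L^2(\partial\D)$ to $L^2(\partial\Sigma)$. It turns $\Pi$ into the projection with kernel $(4\pi)^{-1}\sech\frac12(\sigma-\overline{\sigma'})$, again denoted by $\Pi$, which commutes with real translations. We call a boundary function holomorphic if $\Pi$ fixes it.

All our functions satisfy $h(\overline\sigma)=\overline{h(\sigma)}$, so we regard them as functions of $s$ on the line $\ell=\{\tau=\pi/2\}$. On $\ell$ we have $\cos t=\tanh s$ and $|b|^2=\Im\zeta=\sech s$, and the crest is at $s=+\infty$. Let $\langle h,\tilde h\rangle=\Re\int_\ell h\overline{\tilde h}\,ds$, and let $P_0$, $P_1$ be the orthogonal projections onto $b$, $b_1$. These two functions are orthogonal, and each has squared norm $\pi$. On $\ell$ put
\[
Jh=-i\overline h,\qquad h^*=\zeta Jh,\qquad\text{so that}\quad f^*=b\overline\ph .
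\]
For holomorphic $h$ we have $\Pi Jh=0$ and $\Pi h^*=P_0h$. Now \eqref{main} becomes
\begin{equation}\label{strip}
\Pi(qf-2yf^*)=cb,\qquad P_0f=b,\qquad y'=\Re(f^2/\zeta),\qquad y(-\infty)=0 .
\end{equation}
Note that $Z'=f^2/\zeta$, that $y'=|f|^2\sin\theta$, and that $q'=-\eps y'/q$. By \eqref{K}, the function $Q=(F+Z)'Z'=K/\sinh^2\sigma$ agrees on $\ell$ with
\begin{equation}\label{Q}
Q^\flat:=-|f|^4-q\big(2\Im(f'\overline f)+|f|^2\sech s\big)-iq'|f|^2 .
\end{equation}

Define
\[
N_kh(s)=\|h\|_{H^k(s-1,s+1)},\qquad \Gamma h=e^{-|\cdot|/2}*h,\qquad \|h\|_k=\sup_s e^{|s|/2}N_kh(s),
\]
and let $X^k$ be the space of boundary functions, holomorphic or not, with $\|h\|_k<\infty$. We write $\lesssim$ for inequality up to a constant independent of $n$, $j$ and $\eps$.

\begin{lemma}\label{lem:comm}
For $k\ge0$ and any real function $p$ of $s$,
\begin{gather}
N_k\Pi h\lesssim\Gamma N_kh,\qquad N_1[\Pi,p]h\lesssim\sup|p'|\;\Gamma\Gamma N_0h,\label{c1}\\
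N_{k+1}[\Pi,p]h\lesssim\Gamma\big(N_kp'\cdot\Gamma N_1h\big),\label{c2}\\
\|[\Pi,p]h\|_{k+1}\lesssim\sup_s\big(e^{3|s|/4}\,N_kp'\cdot\Gamma N_1h\big).\label{c3}
\end{gather}
\end{lemma}

\begin{proof}
Near the diagonal, $\Pi$ is a combination of the identity, the Hilbert transform $\mathcal H$ and an operator with smooth kernel. For the part involving $\mathcal H$, subtract a constant from $p$ and cut off. The commutator bound in \eqref{c1} is then Calder\'on's theorem \cite{Cal} that $[\mathcal H,p]\colon L^2\to H^1$ for Lipschitz $p$. For \eqref{c2}, each frequency of $[\mathcal H,p]h$ comes from frequencies of $p$ which are at least as large. Hence the $H^{k+1}$ norm is $\lesssim\|p\|_{H^{k+1}}\|\widehat h\|_{L^1}\lesssim\|p\|_{H^{k+1}}\|h\|_{H^1}$.

Away from the diagonal, the kernel of $\Pi$ and its derivatives are $O(e^{-|s-s'|/2})$. We write $p(s)-p(s')$ as the integral of $p'(s'')$ over the points $s''$ between $s'$ and $s$, for which $|s-s'|=|s-s''|+|s''-s'|$. This gives \eqref{c1} and \eqref{c2}. Finally, $\Gamma e^{-3|\cdot|/4}\lesssim e^{-|\cdot|/2}$ gives \eqref{c3}.
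\end{proof}

\subsection{The exact solutions revisited}

A \emph{base} is one of the two families
\[
\ph_R=1\qquad\text{or}\qquad \ph_R=\frac{1+A\zeta}{1-A\zeta},\quad R=2\ph_R(A).
\]
The second is the Crapper wave. Its Fourier coefficients are $\ph_m=y_m=2A^m$ for $m\ge1$, so the $m$th coefficient of $y\overline\ph$ is $\ph_m\ph_R(A)$, and \eqref{main} holds with $\eps=0$. The next lemma is Okamoto's uniqueness theorem for Crapper's waves \cite{Oka} in our notation. We recall the argument.

\begin{lemma}\label{lem:oka}
Let $\ph$ be a smooth solution of \eqref{main} with $\eps=0$, free of zeros on $\overline\D$, such that $0\le\theta\le\pi$ for $0<t<\pi$. Then $\ph$ is a base.
\end{lemma}

\begin{proof}
Suppose $\ph\not\equiv1$, and write $\partial=\zeta\partial_\zeta$. By \eqref{K}, $K\equiv1$. Thus $\partial F=\ph^{-2}-\ph^2$, and $u=\log|\ph|^2$ satisfies $|\partial_t|u=\theta_t=(2/R)\sinh u$. It follows that $u_t$ and $v=-\Im F=R\sin\theta$ are both odd solutions of $|\partial_t|v=(2/R)(\cosh u)v$. The inverse of $|\partial_t|$ on odd functions has a positive kernel on $(0,\pi)^2$, and $v\ge0$ there. By the Perron--Frobenius theorem, $u_t$ is a multiple of $v$.

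Hence $\partial\ph/\ph$ is a multiple of $F-c$, and $\partial(\partial\ph/\ph)$ is a multiple of $\ph^2-\ph^{-2}$. Integrating once, $\partial\ph=\kappa(\ph^2-1)$ for a constant $\kappa$. Since $\ph_\zeta(0)>0$, we have $\kappa=\frac12$, so $\ph=(1+A\zeta)/(1-A\zeta)$ with $0<A<1$. Equation \eqref{main} then determines $R$.
\end{proof}

Put $h_0=b\ph_R$, and $h_j=\sqrt R\,b$ for $j\ge1$. With $p(-\infty)=0$, define
\begin{align*}
\E_0(h)&=Rh-2\Pi\big(p\,(\Pi h)^*\big)=Rh-2[\Pi,p](\Pi h)^*-2pP_0h, & p'&=\Re(h^2/\zeta),\\
\E_j(h)&=Rh-2\Pi\big(p\,J\Pi h\big)=Rh-2[\Pi,p]J\Pi h, & p'&=\Re h^2\qquad(j\ge1).
\end{align*}
By Lemma~\ref{lem:comm} these are bounded cubic polynomial maps of $X^2$ and of $X^3$. We have $\E_0(h_0)\in\R b$. For $h=h_1$ we have $p=R(1+\Re\zeta)$ and $Jh=\sqrt R\,b\overline\zeta$, whence $\E_1(h_1)=0$. This solution is the rotating disk. Let
\[
L_0=(1-P_0)D\E_0(h_0)+P_0,\qquad L_j=(1-P_1)D\E_j(h_j)+P_1\quad(j\ge1).
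\]

\begin{lemma}\label{lem:inv}
The operators $L_j$ are invertible on $X^2$ and on $X^3$, uniformly for $R\in I$.
\end{lemma}

\begin{proof}
Let $k\in\{2,3\}$. If a bounded sequence in $X^k$ tends to zero locally in $H^{k-1}$, then the corresponding variations of $p'$ are $O(e^{-|s|})$ and tend to zero locally. So by \eqref{c3} its image under $L_j-R$ tends to zero in $X^k$. Thus $L_j-R$ is compact. As $L_j$ depends continuously on $R$, it suffices to prove injectivity. An element of the kernel is holomorphic, say $b\dot\ph$ with $\dot\ph=\sum_{m\ge0}\dot\ph_m\zeta^m$.

For the disk, the variation of $p$ is $2\sqrt R\,\Re\sum\dot\ph_m\zeta^{m+1}/(m+1)$ plus a constant, and
\[
D\E_1(h_1)b\dot\ph=Rb\Big(-2\dot\ph_0+\sum_{m\ge2}\frac{m-1}{m+1}\dot\ph_m\zeta^m\Big).
\]
So $L_1$ is injective. For either base, $\dot\ph_0=0$. For the flat base, $(R-2/m)\dot\ph_m=0$ for $m\ge1$, and $R>2$.

For the Crapper base we argue as in \cite{HW}, by means of a complex ODE. Define $Y$ by $\zeta Y_\zeta=\ph_R\dot\ph$ and $Y(0)=0$, so that the variation of $y$ is $2\Re Y$ plus a constant. Let $\varrho=\ph_R(A)=R/2$. Summing the positive modes of the linearized equation gives
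\[
\frac{\varrho\,\zeta Y_\zeta}{\ph_R}=2\zeta\,\frac{Y-Y(A)}{\zeta-A}-Y+\frac{2A^2Y_\zeta(A)}{\varrho}\,\frac{\zeta}{1-A\zeta}.
\]
Differentiate at $\zeta=A$. The terms in $Y_{\zeta\zeta}(A)$ cancel and leave $4A^2Y_\zeta(A)/(\varrho(1-A^2)^2)=0$. Evaluating at $\zeta=A$ then gives $Y(A)=0$. Hence $\varrho\zeta Y_\zeta/\ph_R=Y(\zeta+A)/(\zeta-A)$. If $Y$ vanished to finite order $m$ at the origin, we would have $\varrho m=-1$. So $Y\equiv0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:over} and \ref{thm:touch}}\label{sec:exist}

\subsection{Splitting the equation}

Fix a base and $n\ge0$. Given $r_0,\dots,r_n\in X^3$ and distances $d_1,\dots,d_n$, let
\begin{equation}\label{ansatz}
s_0=0,\qquad s_j=d_1+\dots+d_j,\qquad f_j=(h_j+r_j)(\cdot-s_j),\qquad f=\sum_{j=0}^nf_j .
\end{equation}
Define $y$ from $f$ as in \eqref{strip}, and $q$ from $y$ as in \eqref{stream}. Put
\[
m_j=s_j-d_j/2,\qquad m_0=-\infty,\qquad m_{n+1}=+\infty,\qquad w(s)=\sum_{j=0}^ne^{-|s-s_j|/2}.
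\]
Let $\chi$ be a smooth nondecreasing function equal to $0$ for $s\le-1$ and to $1$ for $s\ge1$. The functions $\chi_j=\chi(\cdot-m_j)-\chi(\cdot-m_{j+1})$ form a partition of unity. In this section and the next, $y_j$ and $q_j$ denote the primitives of $\chi_jy'$ and $\chi_jq'$ which vanish at $-\infty$. Set
\[
E_j=qf_j+[\Pi,q_j]f-2\Pi\big(y_j(\Pi f)^*\big),
\]
so that
\begin{equation}\label{sum}
\sum_{j=0}^nE_j=q(f-\Pi f)+\Pi\big(qf-2y(\Pi f)^*\big).
\end{equation}
We shall solve
\begin{equation}\label{proj}
(1-P_0)E_0+P_0(f-b)=0,\qquad (1-P_1)\big(E_j(\cdot+s_j)\big)+P_1r_j=0\quad(1\le j\le n),
\end{equation}
together with $n$ equations for the distances, in the convex set
\[
\B=\{(r,d):\ \max_j\|r_j\|_3\le\rho,\ \ \min_jd_j\ge\Lambda\}.
\]
Here $\rho\le1$, $\Lambda$ is large and $(n+1)\eps\le\delta$. Lipschitz constants on $\B\times I$ refer to the distance
\[
\max_j\|r_j-\tilde r_j\|_2+\max_j|d_j-\tilde d_j|+|R-\tilde R|,
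\]
for which $\B\times I$ is complete. We write $\eta$ for any quantity which tends to zero as $\Lambda\to\infty$ and $\delta\to0$, uniformly in $n$ and $j$.

\begin{lemma}\label{lem:err}
The error $e_j=E_j(\cdot+s_j)-\E_j(h_j+r_j)$ satisfies $\|e_j\|_3\le\eta$, and it is $\eta$-Lipschitz with values in $X^2$. The same holds for $P_0(f-f_0)$.
\end{lemma}

\begin{proof}
Measure $s$ from $s_j$, and let $\hat f=f-f_j$. A point of $\supp\chi_j$ is at distance at least $\max(|s|,\Lambda/2)-2$ from every other center $s_k$, and the centers are $\Lambda$-separated. Hence, on $\supp\chi_j$,
\begin{equation}\label{far}
N_3\hat f\lesssim\min(e^{-|s|/2},\eta),\qquad\Gamma\Gamma N_3\hat f\le\eta,\qquad
N_3(\zeta-1)+\Gamma N_3(\zeta-1)\le\eta\ \text{ if }j\ge1 .
\end{equation}
Let $p$ be the function appearing in $\E_j(h_j+r_j)$. Then
\[
N_3(\chi_jy'-p')\lesssim\min(e^{-|s|},\eta)\le\eta\,e^{-3|s|/4}.
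\]
For $j\ge1$ we have
\[
\Pi\big(y_j(\Pi f)^*\big)-[\Pi,p]J\Pi f_j=[\Pi,y_j-p]J\Pi f_j+[\Pi,y_j]\big((\Pi\hat f)^*+(\zeta-1)J\Pi f_j\big)+y_jP_0f .
\]
The two commutators are $O(\eta)$ in $X^3$ by \eqref{c3} and \eqref{far}. So is the last term, since $N_3y_j\lesssim\min(1,e^{s})$ and $N_3P_0f\lesssim e^{-(s_j+s)/2}$. For $j=0$ the same decomposition holds with $*$ in place of $J$ and without the term in $\zeta-1$. The last term is then compared with $pP_0f_0$, using $|\langle\hat f,b\rangle|\le\eta$. Finally $|y|\lesssim n+1$, so $N_3(q-R)\lesssim\delta$ and $N_3(\chi_jq')\lesssim\eps e^{-|s|}$. Thus $(q-R)f_j+[\Pi,q_j]f$ is $O(\delta)$ in $X^3$.

For the Lipschitz bounds it suffices, by convexity, to consider small increments, and we repeat these estimates with one factor replaced by its increment. Changing the distances by at most $\Delta$ moves $f_k$ relative to $s_j$ by at most $|k-j|\Delta$. It moves $\zeta$ and $b$ by at most $j\Delta$, and the edges of $\chi_j$ by at most $\Delta$. This costs one derivative, which is available because $r_k\in X^3$. The factors $|k-j|$ and $j$ are absorbed in \eqref{far} by the geometric decay in $k-j$ and in $j$. In the same way, the increment of $y(\cdot+s_j)$ is $O(n+1)$ times the distance between the arguments, uniformly in local $H^2$ norms. So the increment of $q(\cdot+s_j)-R$ is $O(\delta)$ times that distance.
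\end{proof}

\subsection{The balance law}

For $1\le j\le n$ let
\begin{gather*}
\Theta_j=\zeta^2\,\Theta(\sigma-m_j),\qquad \Theta(\sigma)=\pi^{-1/2}\int_{-\infty}^\sigma e^{-z^2}dz,\\
\N_j=-\int_\ell\Re Q^\flat\,\Im\Theta_j\,ds,\qquad \W_j=\int_\ell\Im Q^\flat\,\Re\Theta_j\,ds,
\end{gather*}
where $Q^\flat$ is defined from $f$ by \eqref{Q}. For a solution of \eqref{strip}, $Q\Theta_j$ is holomorphic in $\Sigma$, decays exponentially, and is real on $\R$. Cauchy's theorem then gives $\Im\int_\ell Q\Theta_j\,ds=0$, that is,
\begin{equation}\label{bal}
\N_j=\W_j\qquad(1\le j\le n).
\end{equation}
Put $\beta_1=\ph_R(1)$, and $\beta_j=\sqrt R$ for $j\ge2$.

\begin{lemma}\label{lem:bal}
On $\B\times I$,
\[
e^{d_j/2}\N_j=2\pi R^{3/2}\beta_j+O(\rho+\eta),\qquad \frac{\W_j}{(n-j+1)\eps}=\frac{\pi R}2+O(\rho+\eta).
\]
The left sides are $O(1)$-Lipschitz in $(r,R)$ and $O(\rho+\eta)$-Lipschitz in $d$.
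\end{lemma}

\begin{proof}
On $\ell$, $\Theta$ approaches $0$ and $1$ at a Gaussian rate, and $\int_\ell\Im\Theta\,ds=\pi/2$. For all $s$ we have $|f|+|f'|\lesssim w\lesssim e^{-d_j/4}e^{|s-m_j|/2}$. For $z=\sigma-m_j$ in any bounded set,
\begin{equation}\label{neck}
e^{d_j/4}f=\sqrt2\,\big(\beta_je^{-z/2}+\sqrt R\,e^{z/2}\big)+O(\rho+\eta)\qquad\text{in }C^1 .
\end{equation}
The main term has $\Im(f'\overline f)=2\sqrt R\beta_je^{-d_j/2}$, independently of $s$. Against a Gaussian weight centered at $m_j$, the terms $|f|^4$ and $|f|^2\sech s$ in \eqref{Q} are $O(\eta e^{-d_j/2})$. So the part $\Re(\zeta^2)\Im\Theta$ of $\Im\Theta_j$ contributes the stated value. The part $\Im(\zeta^2)\Re\Theta$ contributes $O(\eta e^{-d_j/2})$, because $\int_{m_j}^\infty e^{-s}w^2\,ds\lesssim d_je^{-s_j}$.

Next, $\Im Q^\flat=\eps y'|f|^2/q$. Insert the partition of unity in $\W_j/\eps$. Each $k\ge j$ contributes $R\int\sech^3s\,ds+O(\rho+\eta)=\pi R/2+O(\rho+\eta)$. All $k<j$ together contribute $O(\eta)$.

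The Lipschitz bounds follow from the same computations, carried out with $s$ measured from $m_j$ for $\N_j$, and from $s_k$ for the $k$th piece of $\W_j$. In these coordinates the main terms do not depend on $d$. An increment of $d$ acts on each remainder by translations and by a change in the factor $e^{d_j/2}$, and is estimated as in Lemma~\ref{lem:err}.
\end{proof}

\begin{proposition}\label{prop:fix}
There are $\rho$, $\Lambda$, $\delta$ such that, for $(n+1)\eps\le\delta$ and $R\in I$, the system \eqref{proj}, \eqref{bal} has exactly one solution in $\B$. For this solution, $\ph=f/b$ is holomorphic, smooth and free of zeros on $\overline\D$, and it solves \eqref{main}. As $(n+1)\eps\to0$,
\begin{equation}\label{asym}
\|r_j\|_3=o(1),\qquad e^{-d_j/2}=\frac{(n-j+1)\eps}{4\sqrt R\,\beta_j}\,(1+o(1)).
\end{equation}
As functions of $R$, the $r_j\in X^2$ are $o(1)$-Lipschitz and the $d_j$ are $O(1)$-Lipschitz.
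\end{proposition}

\begin{proof}
By Lemmas~\ref{lem:inv} and \ref{lem:err}, \eqref{proj} can be written as $r_j=T_j(r,d,R)$. Here $-L_jT_j$ is the sum of the projected error terms and of terms quadratic and cubic in $r_j$. Thus $\|T_j\|_3\lesssim\rho^2+\eta$, and $T_j$ is $O(\rho+\eta)$-Lipschitz into $X^2$. We write \eqref{bal} as
\[
d_j=S_j(r,d,R):=2\log\frac{e^{d_j/2}\N_j}{\W_j}=2\log\frac{4\sqrt R\,\beta_j}{(n-j+1)\eps}+O(\rho+\eta).
\]
By Lemma~\ref{lem:bal}, $S_j$ is $O(1)$-Lipschitz in $(r,R)$ and $O(\rho+\eta)$-Lipschitz in $d$. Give the $d$ component of the distance a small fixed weight. Then choose $\rho$ small, $\Lambda$ large and $\delta\le e^{-\Lambda/2}$ small, in this order. The map $(T,S)$ becomes a contraction of $\B$, which proves existence and uniqueness. As $(n+1)\eps\to0$ the same argument works with $\rho\to0$ and $\Lambda\to\infty$, and by uniqueness it yields the same solution. This proves \eqref{asym} and the Lipschitz bounds.

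By \eqref{proj}, $P_0f=b$ and
\[
\sum_jE_j=cb+u,\qquad u=\sum_{k=1}^n\lambda_k\,b_1(\cdot-s_k),
\]
for some real $c$ and $\lambda_k$. Pairing this with $f-\Pi f$ and using \eqref{sum}, we get $\int q|f-\Pi f|^2=0$. So $f$ is holomorphic.

Let $f^0=\sum_jh_j(\cdot-s_j)$. Both $\ph_R$ and
\begin{equation}\label{shift}
\frac{b(\sigma-a)}{b(\sigma)}=\frac1{\cosh(a/2)-\zeta\sinh(a/2)},\qquad a>0,
\end{equation}
map the upper half disk into the closed first quadrant. Hence $|f^0|$ is comparable to $w$ on $\overline\Sigma$, and the maximum principle gives
\begin{equation}\label{rel}
|f/f^0-1|\lesssim\max_j\|r_j\|_3\qquad\text{on }\overline\Sigma .
\end{equation}
In particular, $\ph$ is bounded above and away from zero.

It remains to show that $u=0$. By \eqref{sum} there is a bounded holomorphic $F$ with $F+2y=(q\overline\ph-\overline{u/b})/\ph$ on the boundary, and $F'$ is bounded as well. For this $F$, the function $Q=(F+Z)'Z'=(F+2y)'Z'-|Z'|^2$ is given on $\ell$ by
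\[
Q=Q^\flat+i(\overline u'f-\overline uf')+\overline uf\sech s .
\]
Cauchy's theorem still gives $\Im\int_\ell Q\Theta_j\,ds=0$. So by \eqref{bal}, with $\Theta_{n+1}=0$,
\[
\Im\int_\ell\big(i(\overline u'f-\overline uf')+\overline uf\sech s\big)(\Theta_j-\Theta_{j+1})\,ds=0\qquad(1\le j\le n).
\]
The weight $\Theta_j-\Theta_{j+1}$ is bounded, is close to $1$ near $s_j$, and has Gaussian decay outside $(m_j,m_{j+1})$. Therefore the coefficient of $\lambda_j$ in the $j$th equation is $-2\sqrt R\langle b',b_1\rangle+O(\rho+\eta)=\pi\sqrt R+O(\rho+\eta)$. The absolute values of the other coefficients have sum $O(\eta)$. Hence all $\lambda_k$ vanish, and $\ph$ solves \eqref{main}.
\end{proof}

\subsection{The shape of the surface}\label{sec:shape}

Consider any sequence of holomorphic functions \eqref{ansatz} with $\max_j\|r_j\|_3\to0$, $\min_jd_j\to\infty$ and $R\to R_\infty$. Here $R_\infty\ge2$, and $R_\infty>2$ if the base is Crapper's. Let $a$ be any sequence of real numbers. By \eqref{rel}, along a subsequence, $f(\cdot+a)/w(a)$ converges locally uniformly on $\overline\Sigma$, and locally in $C^1$ on $\ell$. The limit is
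\begin{itemize}
\item[(a)] a positive multiple of a translate of $h_0$, if $a$ is bounded;
\item[(b)] a positive multiple of a translate of $b$, if $a-s_j$ is bounded for some $j\ge1$;
\item[(c)] $\alpha e^{-\sigma/2}+\alpha'e^{\sigma/2}$ with $\alpha,\alpha'\ge0$ not both zero, if the distance from $a$ to all the centers tends to infinity. In this case $w(a)\to0$, and $\alpha=0$ if $a\to-\infty$.
\end{itemize}
We compute $\xi=\Im Z$ on $\ell$ from
\begin{equation}\label{xi}
\xi(s)=\pi+\int_{-\infty}^s\Im(f^2/\zeta)\,ds',\qquad\qquad
\xi(s)=\int_0^{\pi/2}\Re\,(f^2/\zeta)(s+i\tau)\,d\tau\quad(s>0).
\end{equation}
The limits in (b) and (c) have argument at most $|\tau|/2$ in absolute value. Also $\theta(a)\to0$ if $a\to-\infty$, and $\xi'=-|f|^2\cos\theta$. So there is $M$ such that, far enough along the sequence:
\begin{itemize}
\item for $s\le-M$, $\xi$ is decreasing and $\pi/2<\xi<\pi$;
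\item for $s\ge M$, $\xi$ is comparable to $w^2$.
\end{itemize}
On bounded sets, $\xi$ converges to the function $\xi_{R_\infty}$ belonging to the base, and $\xi(s_j+s)\to R_\infty\sech s$ for $j\ge1$. Thus $\xi>0$ everywhere. The wave is embedded, touching or overlapping according as $\Xi:=\sup_{s\ge-M}\xi$ is less than, equal to or greater than $\pi$. Moreover
\begin{equation}\label{Xi}
\Xi\longrightarrow\max\Big(\sup_{s\ge-M}\xi_{R_\infty},\ R_\infty\Big),
\end{equation}
where the second entry is omitted if $n=0$. Since $R_*<\pi$, the right side minus $\pi$ has the sign of $R_\infty-R_*$ for the Crapper base. For the flat base it has the sign of $R_\infty-\pi$ if $n\ge1$, and it is negative if $n=0$.

\begin{proof}[Proof of Theorem~\ref{thm:over}]
Let $\Cw_n(R)$ and $\Dw_n(R)$ be the solutions of Proposition~\ref{prop:fix} for the Crapper base and the flat base. It suffices to argue along sequences with $(n+1)\eps\to0$.

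We first prove that they are Stokes waves, that is, $\sin\theta>0$ on $\ell$. The function $v=-\Im F$ is bounded and harmonic for $0<\tau<\pi/2$. It vanishes for $\tau=0$, and on $\ell$ it equals $q\sin\theta$, which tends to zero as $s\to\pm\infty$. Since $\partial_\tau v=-\Re F'$, differentiating \eqref{V} gives
\[
\partial_\tau v=Wv\quad\text{on }\ell,\qquad W=\theta'+\frac{2|f|^2}q+\frac{\eps|f|^2\cos\theta}{q^2}.
\]
Let $U=\Im\zeta+\mu\tau$. Because $\min I>2$, we can fix $\mu>0$ so small that on $\ell$
\[
W_\mu:=\frac{\partial_\tau U}U=\frac{\sech^2s+\mu}{\sech s+\mu\pi/2}\ge\frac{2\sech s}{\min I}+c_0
\]
for some $c_0>0$. Suppose that $v<0$ somewhere on $\ell$. Then $v/U$ has a negative minimum $-m$ on $\ell$, at some $s=a$. The Hopf lemma for $v+mU\ge0$ gives $W(a)>W_\mu(a)$.

Pass to the limit at $a$. In case (a) with the Crapper base, in case (b), and in case (c) with $\alpha\alpha'>0$, the limit of $\sin\theta(a)$ is positive. This contradicts $v(a)<0$. In case (a) with the flat base, $W(a)-2\sech a/R\to0$. In case (c) with $\alpha\alpha'=0$, $W(a)\to0$. Both contradict $W(a)>W_\mu(a)$. Hence $v\ge0$. As $\ph\not\equiv1$, the Hopf lemma and $\partial_\tau v=Wv$ give $v>0$ on $\ell$.

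On $\supp\chi_j$, $Z'=f^2/\zeta$ is $O(e^{-|s-s_j|})$ along $\ell$. It converges locally to the derivative of the base profile if $j=0$, and of $R\tanh\frac12(\sigma-s_j)$ if $j\ge1$. This gives the shape of each piece, and the height. Since $\xi$ is comparable to $w^2$ for $s\ge M$, its minimum over $[s_{j-1},s_j]$ is attained at bounded distance from $m_j$. There \eqref{neck}, \eqref{rel} and \eqref{xi} give
\[
e^{d_j/2}\xi(m_j+s)=2\big(\beta_j^2e^{-s}+Re^{s}+\pi\sqrt R\beta_j\big)+o(1).
\]
The minimum of the right side is $2(\pi+2)\sqrt R\beta_j+o(1)$. The width of the neck is twice the minimum of $\xi$, so its value follows from \eqref{asym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:touch}]
The function $\Xi$ is continuous in $R$. By \eqref{Xi}, it suffices to show that it is strictly increasing on a fixed neighborhood of $R_*$ for $\Cw_n$, and of $\pi$ for $\Dw_n$.

In the first case, $\Xi=\max_{|s|\le M}\xi(s)$ if $M$ is large. By Proposition~\ref{prop:fix} and the first formula in \eqref{xi}, $\xi(s)-\xi_R(s)$ is $o(1)$-Lipschitz in $R$ for $|s|\le M$. On that interval $\partial_R\xi_R$ has a positive lower bound.

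In the second case, $\Xi$ is the maximum of $\xi(s_j+s)$ over $1\le j\le n$ and $|s|\le1$. By Proposition~\ref{prop:fix} and the Poisson formula in $\Sigma$, the function $f(\cdot+s_j)-\sqrt R\,b$ is $o(1)$-Lipschitz in $R$ on bounded subsets of $\overline\Sigma$. By the second formula in \eqref{xi}, so is $\xi(s_j+s)-R\sech s$.

In both cases $\Xi$ is a maximum of functions which increase at a definite rate.
\end{proof}

\section{Proof of Theorem~\ref{thm:class}}\label{sec:class}

Consider a sequence of admissible Stokes waves with $\eps(1+H)\to0$. We shall show that, along a subsequence, they have the form \eqref{ansatz} with $(r,d)\in\B$ solving \eqref{proj} and \eqref{bal}. We suppress the index of the sequence and pass to subsequences freely. Admissibility is used in the form
\begin{equation}\label{adm}
|\Im\tZ|\le\pi\quad\text{in }\overline\D,
\end{equation}
which holds because $\Im\tZ=\xi-t$ on the upper semicircle.

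\paragraph{Step 1. Bounds on the parameters.}
Write $F=c+F_1\zeta+\cdots$ and $\ph=1+\ph_1\zeta+\cdots$. For $0<t<\pi$ we have $\theta>0$, $\Im K<0$ by \eqref{K}, and $-\Im F=q\sin\theta\le R\theta$. Taking first sine coefficients gives
\[
\ph_1>0,\qquad F_1+4\ph_1<0,\qquad -F_1\le2R\ph_1 .
\]
Hence $R>2$. Consequently $q-R\to0$ uniformly, and $\int|q'|\,ds\to0$.

Let $\|\cdot\|$ be the normalized $L^2(\partial\D)$ norm, and let $B=\|\ph-1\|>0$. Pairing \eqref{main} with $\ph-1$ gives
\[
\mean\big(q|\ph-1|^2\big)+\Re\mean\big(q(\ph-1)\big)=2\Re\mean\big(y(\ph-1)^2\big)+2\Re\mean\big(y(\ph-1)\big).
\]
In the first term on the right we may replace $y$ by $y-\tZ=-i\Im\tZ$, so that term is at most $2\pi B^2$. Next, $\|y-\mean y\|\le\pi$ by \eqref{adm}. Also $\|y-\mean y\|\lesssim\|\ph^2-1\|_{L^1}\lesssim B(2+B)$, because $\zeta\tZ_\zeta=\ph^2-1$. Together these give $\|y-\mean y\|\lesssim B$, and then $\|q-\mean q\|\lesssim\eps B$. Thus $B^2\min q\lesssim B^2$. So $R$ is bounded, and we may assume $R\to R_\infty\ge2$.

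Since $\ph$ maps the upper half disk into the first quadrant, it is positive and increasing on $(-1,1)$, and its Taylor coefficients are bounded by $2$. Hence
\[
\mean y=\int_0^1\frac{1-\ph(-x)^2}{x}\,dx\lesssim1,
\]
and $c=\mean(V-2y)$ is bounded. The holomorphic function $\Phi=F+2\tZ$ has boundary values $V+2i\Im\tZ$, so it is uniformly bounded too.

\paragraph{Step 2. Uniform regularity in the strip.}
The real part of $\tZ'$ is the Poisson integral of $y'\ge0$. So, for $h\le l\le1$,
\[
\Re\tZ'\big(s+i(\pi/2-l)\big)\gtrsim\frac{y(s+h)-y(s-h)}l .
\]
The left side is $\partial_\tau\Im\tZ$. Integrating in $l$ and using \eqref{adm}, we obtain
\begin{equation}\label{mod}
y(s+h)-y(s-h)\lesssim\frac1{\log(1/h)}\qquad(0<h\le\tfrac12).
\end{equation}
Since $y\le2\mean y$ at $s=0$, it follows that $y\lesssim1+|s|$. Also by \eqref{adm}, $|f|^2=|\zeta\tZ'+\zeta'|\lesssim1/\operatorname{dist}(\sigma,\partial\Sigma)$. Integrating up to the boundary shows that the boundary values of $f$ are bounded in $H^{-1}_{\rm ul}$, where `ul' means uniformly local.

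Write \eqref{strip} as
\begin{equation}\label{boot}
qf=(c+2y)b+2[\Pi,y]f^*-[\Pi,q]f .
\end{equation}
Split each of $y$ and $q$ into its mollification at a small fixed scale and a remainder. By \eqref{mod} the remainders are uniformly small, so their commutators have small norm on $L^4_{\rm ul}$. The commutators with the mollified functions have smooth, exponentially decaying kernels, and map $H^{-1}_{\rm ul}$ to $L^\infty$. Absorbing the small terms shows that $f$ is bounded in $L^4_{\rm ul}$.

Then $y$ and $q$ are uniformly H\"older continuous with exponent $\frac12$. The commutator kernels are therefore $O(|s-s'|^{-1/2})$ near the diagonal, and \eqref{boot} bounds $f$ in $L^\infty$. Now \eqref{c1}, followed by \eqref{c2}, bounds $f$ in $H^k_{\rm ul}$ for every $k$.

\paragraph{Step 3. Local limits.}
The Schwarz formula for $K$, with \eqref{K}, reads in the strip
\[
Q(\sigma)-\frac1{\sinh^2\sigma}=\frac1\pi\int_\ell q'|f|^2\,\frac{\cosh s'}{\sinh\sigma\,\cosh(\sigma-s')}\,ds' .
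\]
For real $|\sigma|\ge1$ the kernel is bounded, so the right side tends to zero uniformly there. Recall also that
\begin{equation}\label{QPhi}
Q=(\Phi-Z+2\log\zeta)'\,Z' .
\end{equation}
Let $f_\infty$ be a local limit of translates $f(\cdot+a)$. By Hurwitz's theorem, it either vanishes identically or has no zeros in $\Sigma$.

If $a\to-\infty$, then $f_\infty=0$, because $0<f\le b$ on the negative real axis.

Suppose that $a\to+\infty$ and $f_\infty\ne0$. Let $Z_\infty$ and $\Phi_\infty$ be the limits of $Z(\cdot+a)-Z(a)$ and $\Phi(\cdot+a)$. Since $Q(\cdot+a)\to0$ on $\R$, \eqref{QPhi} gives $\Phi_\infty=Z_\infty-Z_0$ for a real constant $Z_0$. On the boundary, $V=qf^*/f$ converges boundedly almost everywhere. Hence its limit is $\Phi_\infty-2i\Im Z_\infty=\overline{Z_\infty}-Z_0$, and has modulus $R_\infty$. So $(Z_\infty-Z_0)/R_\infty$ is an inner function. It is univalent, because $\Re Z_\infty'>0$ in the convex set $\Sigma$. It is therefore a conformal map onto $\D$, real and increasing on $\R$. In other words, $f_\infty$ is a translate of $\sqrt{R_\infty}\,b$.

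Finally let $a=0$, and call the limit $f_{\rm b}=b\ph_{\rm b}$. For this limit $K\equiv1$. On the positive real axis, \eqref{QPhi} becomes $(\Phi-Z+2\log\zeta)'=1/(\ph_{\rm b}^2\sinh\sigma)$, and $\ph_{\rm b}\ge1$ there. As $\Phi$ is bounded, $Z$ stays bounded as $\sigma\to+\infty$. Since $Z'$ is bounded for $s\ge1$, the limiting $y$ is bounded. By a diagonal argument, each limit of translates of $f_{\rm b}$ at infinity is of one of the types already found, and a disk would raise $y$ by $2R_\infty$. So $f_{\rm b}\to0$ as $s\to\pm\infty$.

Fix $M_0$ with $f_{\rm b}<\frac14$ on the real half line $[M_0,\infty)$. Let $s_1^0<\dots<s_n^0$ be the local maxima of $f$ on that half line at which $f>\frac12$, and let $s_0^0=0$. The list of possible limits shows that $\min_j(s_j^0-s_{j-1}^0)\to\infty$, and that
\begin{equation}\label{unif}
\sup_sN_3\Big(f-f_{\rm b}-\sum_{j=1}^n\sqrt R\,b(\cdot-s_j^0)\Big)\to0 .
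\end{equation}
Indeed, if \eqref{unif} failed along a sequence of points, translating to those points would produce a limit not on the list. Each $j\ge1$ contributes at least $R$ to $H$, so $(n+1)\eps\to0$.

\paragraph{Step 4. Exponential decay, and the base.}
Let $N=N_3f$. By \eqref{boot} and \eqref{c2},
\begin{equation}\label{dec}
N\lesssim N_3\big((c+2y)b\big)+\Gamma(N^2\,\Gamma N).
\end{equation}
Let $\tilde w=\sum_{j=0}^ne^{-2|s-s_j^0|/5}$, so that $\Gamma\tilde w\lesssim\tilde w$. The first term on the right of \eqref{dec} is $\lesssim\tilde w$. The number $m=\sup N/\tilde w$ is finite for each wave. Given $\gamma>0$, \eqref{unif} shows that $N\le\gamma$ outside a fixed distance from the centers. So $N^2\,\Gamma N\le(C\gamma^2m+C_\gamma)\tilde w$. Taking $\gamma$ small in \eqref{dec} gives $m\lesssim1$.

It follows that $N^2\,\Gamma N\lesssim\sum_je^{-6|s-s_j^0|/5}$ and $y\lesssim\sum_j\min(1,e^{4(s-s_j^0)/5})$. Using \eqref{dec} once more,
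\begin{equation}\label{crit}
N\lesssim\sum_{j=0}^ne^{-|s-s_j^0|/2}.
\end{equation}
In particular $\ph_{\rm b}$ is bounded. It solves \eqref{main} with $\eps=0$, so it is smooth. It has no zero on $\partial\D$ either. Otherwise $\zeta F_\zeta=\ph_{\rm b}^{-2}-\ph_{\rm b}^2$ would grow at least like $(1-|\zeta|)^{-2}$ along a radius, whereas the limiting $F=\Phi-2\tZ$ is bounded. By Lemma~\ref{lem:oka}, $\ph_{\rm b}$ is a base, with parameter $R_\infty$. We use this base from now on.

\paragraph{Step 5. The decomposition.}
For any choice of $s_j\in[s_j^0-1,s_j^0+1]$, $1\le j\le n$, form $\chi_j$, $y_j$ and $q_j$ as in Section~\ref{sec:exist}. Define $f_j$ by
\[
qf_j=2[\Pi,y_j]f^*+2y_jb-[\Pi,q_j]f+\delta_{j0}\,cb\qquad(0\le j\le n).
\]
By \eqref{boot}, $\sum_jf_j=f$, and so $E_j=\delta_{j0}\,cb$.

We claim that $f_j(\cdot+s_j^0)-h_j\to0$ in $X^3$, uniformly in $j$ and in the choice of the centers. Measure $s$ from $s_j^0$, and let $p$ be the function in $\E_j(h_j)$. By \eqref{crit} and \eqref{unif}, $N_2(\chi_jy'-p')$ is $O(e^{-|s|})$ and tends to zero locally. It is therefore $o(1)e^{-3|s|/4}$. Also $f^*$ is bounded in $H^1_{\rm ul}$, and it converges locally to $Jh_j$ if $j\ge1$ and to $h_0^*$ if $j=0$. By \eqref{c3}, $[\Pi,y_j]f^*$ converges in $X^3$ to the commutator in $\E_j(h_j)$. As in Lemma~\ref{lem:err}, $[\Pi,q_j]f\to0$, while $y_jb\to0$ for $j\ge1$ and $y_0b\to pb$. Finally $q-R\to0$ in $H^3_{\rm ul}$. The claim now follows from the equations satisfied by the $h_j$.

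By the claim and \eqref{shift},
\[
\langle f_j,b_1(\cdot-s_j)\rangle=\pi\sqrt R\,\frac{\sinh(a_j/2)}{\cosh^2(a_j/2)}+o(1),\qquad a_j=s_j^0-s_j .
\]
The left sides depend continuously on $(s_1,\dots,s_n)$. By the Poincar\'e--Miranda theorem, we can choose the centers so that they all vanish, and then $\max_j|a_j|\to0$. With $r_j=f_j(\cdot+s_j)-h_j$ we now have $\max_j\|r_j\|_3\to0$ and $\min_jd_j\to\infty$. Equations \eqref{proj} hold by construction, and \eqref{bal} holds because $f$ solves \eqref{strip}.

\paragraph{Conclusion.}
Suppose that $R\in I$. Far enough along the subsequence, the wave is the unique solution of Proposition~\ref{prop:fix}. For the flat base with $n=0$ that solution is $\ph\equiv1$, which is not a Stokes wave. So the wave is $\Cw_n(R)$ or $\Dw_n(R)$.

Suppose instead that the waves are touching, with no assumption on $R$. The discussion leading to \eqref{Xi} applies to the decomposition in Step~5, and shows that $R_\infty$ is $R_*$ or $\pi$. Hence eventually $R\in[3,4]\subset I$, and by Theorem~\ref{thm:touch} the wave is $\Cw_n^\sharp$ or $\Dw_n^\sharp$.

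Thus there is no sequence of counterexamples with $\eps(1+H)\to0$, and Theorem~\ref{thm:class} follows. \qed

\section{Extensions}\label{sec:ext}

We close with three questions which the arguments above do not settle.

\paragraph{Taller waves.} When $\eps H$ is of order one, the lowest necks are no longer thin, and the stack should no longer resemble a chain of disks. We do not classify such waves. In particular, we prove no upper bound for the total number of touching waves. The constants $\delta$ and $\delta'$ are not explicit.

\paragraph{Joining the curves.} The computations in \cite{DH} suggest that $\Dw_n$ turns into $\Cw_n$ near $R=2$, where the Crapper waves bifurcate from flat water and Lemma~\ref{lem:inv} fails. No touching wave with $\eps(1+H)\le\delta'$ occurs there, by Theorem~\ref{thm:class}. However, we have not proved that the two curves join, and so we do not determine the order in which numerical continuation meets the touching waves.

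\paragraph{Finite depth.} The disks and the balance law are local features of the flow, and we expect similar stacks over a flat bed at any depth. A proof along the present lines would need a version of \eqref{main} in an annulus.

\begin{thebibliography}{99}

\bibitem{ABKT} A.~Abanov, C.~B\'en\'eteau, D.~Khavinson and R.~Teodorescu, \emph{A free boundary problem associated with the isoperimetric inequality}, arXiv:1601.03885.

\bibitem{CH} M.~Cadiot and S.~V.~Haziot, \emph{Global bifurcation and the constructive existence of overhanging periodic steady water waves}, arXiv:2607.13567.

\bibitem{Cal} A.~P.~Calder\'on, \emph{Commutators of singular integral operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{53} (1965), 1092--1099.

\bibitem{CSV} A.~Constantin, W.~Strauss and E.~V\u arv\u aruc\u a, \emph{Global bifurcation of steady gravity water waves with critical layers}, Acta Math. \textbf{217} (2016), 195--262.

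\bibitem{Crapper} G.~D.~Crapper, \emph{An exact solution for progressive capillary waves of arbitrary amplitude}, J. Fluid Mech. \textbf{2} (1957), 532--540.

\bibitem{DPMW} J.~D\'avila, M.~del Pino, M.~Musso and M.~H.~Wheeler, \emph{Overhanging solitary water waves}, arXiv:2409.01182.

\bibitem{DH} S.~A.~Dyachenko and V.~M.~Hur, \emph{Stokes waves with constant vorticity: folds, gaps and fluid bubbles}, J. Fluid Mech. \textbf{878} (2019), 502--521; arXiv:1903.00097.

\bibitem{Gon} F.~Gon\c calves, \emph{Gravity water waves over constant vorticity flows: from laminar flows to touching waves}, preprint.

\bibitem{HHP} L.~Hauswirth, F.~H\'elein and F.~Pacard, \emph{On an overdetermined elliptic problem}, Pacific J. Math. \textbf{250} (2011), 319--334.

\bibitem{HW0} V.~M.~Hur and M.~H.~Wheeler, \emph{Exact free surfaces in constant vorticity flows}, J. Fluid Mech. \textbf{896} (2020), R1.

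\bibitem{HW} V.~M.~Hur and M.~H.~Wheeler, \emph{Overhanging and touching waves in constant vorticity flows}, J. Differential Equations \textbf{338} (2022), 572--590; arXiv:2107.14014.

\bibitem{Kap} N.~Kapouleas, \emph{Complete constant mean curvature surfaces in Euclidean three-space}, Ann. of Math. (2) \textbf{131} (1990), 239--330.

\bibitem{KTC} V.~D.~Kunz, S.~Tanveer and D.~G.~Crowdy, \emph{Extension of a mathematical analogy between vortical flows without surface tension and irrotational capillary flows}, arXiv:2610.10146.

\bibitem{Oka} H.~Okamoto, \emph{Uniqueness of Crapper's pure capillary waves of permanent shape}, J. Math. Sci. Univ. Tokyo \textbf{12} (2005), 67--75.

\bibitem{SS} J.~A.~Simmen and P.~G.~Saffman, \emph{Steady deep-water waves on a linear shear current}, Stud. Appl. Math. \textbf{73} (1985), 35--57.

\bibitem{TP} A.~F.~Teles da Silva and D.~H.~Peregrine, \emph{Steep, steady surface waves on water of finite depth with constant vorticity}, J. Fluid Mech. \textbf{195} (1988), 281--302.

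\bibitem{VB} J.-M.~Vanden-Broeck, \emph{New families of steep solitary waves in water of finite depth with constant vorticity}, European J. Mech. B Fluids \textbf{14} (1995), 761--774.

\end{thebibliography}

\end{document}
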